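\documentclass[12pt,oneside,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bg}{\bar g}
\newcommand{\LD}{\mathrm{LD}}
\newcommand{\dimH}{\dim_{\mathrm{H}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
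\newtheorem*{beck}{Beck's Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Kronecker sequences of low discrepancy]{An entropy approach to two-dimensional Kronecker sequences of low discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are vectors $\alpha\in\R^2$ whose Kronecker sequence $(l\alpha \bmod 1)_{l\geq0}$ has discrepancy
\[
D_N(\alpha)=O\big((\log N)^2/N\big),
\]
and that these vectors have Hausdorff dimension two in every non-empty open set. This gives a positive answer, in dimension two, to the question of whether a multidimensional Kronecker sequence can be a low-discrepancy sequence. The metric bound of Beck (Ann. of Math., 1994) is larger by a factor exceeding $\log\log N$, and this loss is necessary for almost every vector. We remove it by constructing a measure that avoids most of the smallest divisors, and by using an entropy inequality to show that the other small divisors cancel, uniformly over all test boxes.
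\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
In 1994, Beck \cite{Beck} determined the order of the discrepancy of a typical Kronecker sequence in every dimension. For $\alpha\in\R^d$ and $N\geq1$, this discrepancy is
\[
D_N(\alpha):=\sup_{x\in[0,1]^d}\left|\frac{\#\big\{0\leq l<N: l\alpha \bmod 1\in\prod_{i=1}^d[0,x_i)\big\}}{N}-x_1\cdots x_d\right|.
\]

\begin{beck}
Let $\varphi$ be positive and increasing. The bound
\[
ND_N(\alpha)\ll(\log N)^d\,\varphi(\log\log N)
\]
holds for Lebesgue almost every $\alpha\in\R^d$ if $\sum_n1/\varphi(n)$ converges, and fails for almost every $\alpha$ if this series diverges.
\end{beck}

\noindent The case $d=1$ is due to Khintchine. For $d\geq2$, Schmidt \cite{Sch64} had earlier obtained the bound $(\log N)^{d+1+\epsilon}$.

A sequence in $[0,1)^d$ is said to have \emph{low discrepancy} if its discrepancy is $O((\log N)^d/N)$. Since the work of Halton \cite{Halton}, many such sequences have been built from digit expansions; see \cite{DT,KN,Nie}. Denote
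\[
\LD_d:=\left\{\alpha\in\R^d:\ \sup_{N\geq2}\frac{ND_N(\alpha)}{(\log N)^d}<\infty\right\}.
\]
By Beck's Theorem this is a null set. When $d=1$ it contains every badly approximable number, as one sees from continued fractions \cite[Chapter 2]{KN}. In higher dimensions that tool is not available, and the following question has long been open. We refer to \cite{Beck,DT,Nie} for the surrounding theory.

\begin{question}\label{q1}
Let $d\geq2$. Is there a $d$-dimensional Kronecker sequence of low discrepancy? If so, how large is $\LD_d$?
\end{question}

To our knowledge, no vector with $d\geq2$ was known to satisfy even $ND_N(\alpha)=o((\log N)^d\log\log N)$. The same iterated logarithm occurs in Bykovskii's bound for finite lattice point sets \cite{Byk}, and in the metric theory of digital Kronecker sequences \cite{LP}.

The classical route to Question \ref{q1} is to forbid small divisors altogether, that is, to find $\alpha$ for which $\|n\cdot\alpha\|\prod_i\max(1,|n_i|)$ is bounded away from zero on $\Z^d\setminus\{0\}$. Here $\|\cdot\|$ is the distance to the nearest integer. The analogous condition on a lattice underlies the low-discrepancy point sets of Skriganov \cite{Skr}. For $d=2$, however, such an $\alpha$ would be a counterexample to Littlewood's conjecture, which asserts that $\liminf_{q\to\infty}q\|q\alpha_1\|\|q\alpha_2\|=0$. Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that the counterexamples, if any, form a set of Hausdorff dimension zero. This leads to a second question.

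\begin{question}\label{q2}
Must every vector in $\LD_2$ be a counterexample to Littlewood's conjecture?
\end{question}

\subsection{Kronecker sequences of low discrepancy exist}
Our main result settles Question \ref{q1} for $d=2$.

\begin{theorem}\label{main}
There exists $\alpha\in\R^2$ such that $ND_N(\alpha)\ll(\log N)^2$ for all $N\geq2$. Moreover, for any non-empty open set $U\subseteq\R^2$ and any set $E\subseteq\R$ of full Lebesgue measure,
\[
\dimH\big(\LD_2\cap U\cap(E\times E)\big)=2.
\]
\end{theorem}

Together with the theorem of \cite{EKL}, this answers Question \ref{q2} negatively.

\begin{corollary}
The vectors in $\LD_2$ that satisfy Littlewood's conjecture form a set of Hausdorff dimension two.
\end{corollary}

\begin{remark} We add three comments.
\begin{itemize}
\item[(i)] By the Koksma--Hlawka inequality, the first $N$ points of such a sequence integrate any function of bounded Hardy--Krause variation with error $O((\log N)^2/N)$.
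\medskip
\item[(ii)] Since $E$ is arbitrary, neither coordinate of $\alpha$ needs to be badly approximable.
\medskip
\item[(iii)] The proof gives no explicit vector, and Question \ref{q1} remains open for $d\geq3$. We use in an essential way that a dyadic range of frequencies is determined by two digit positions, one in each coordinate of $\alpha$.
\end{itemize}
\end{remark}

\subsection{Cancellation among small divisors: an entropy approach}
Let $L\asymp\log N$. As in \cite{Beck}, Poisson summation reduces the problem to bounding, uniformly in $y\in\R^2$, a truncation of the sum
\[
\sum_{m,n_1,n_2}\frac{e^{2\pi i n\cdot y}}{n_1n_2(n\cdot\alpha-m)}.
\]
For typical $\alpha$ there are about $L^2/H$ terms of size about $H$. Thus each of the $O(\log L)$ dyadic ranges of $H$ has total absolute value about $L^2$, which accounts for the factor $\log\log N$. We remove it in two steps.
\begin{itemize}
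\item[(i)] We construct a measure $\mu$, of dimension close to two and with Lebesgue marginals, for which the terms with $H$ much larger than $L$ are negligible.
\medskip
\item[(ii)] We show that the terms with $H\asymp2^{-j}L$ cancel, with a saving that is summable in $j$. The difficulty is that $y$ may depend on $\alpha$. We bound the failure of cancellation by the information which $y$ carries about $\alpha$ at a scale depending on $j$, and show that these quantities have a telescoping sum.
\end{itemize}

The closest earlier work to step (i) is Badziahin's construction \cite{Bad} of vectors that avoid very small products. His result loses an iterated logarithm, which we cannot afford, and we use a different construction. Step (ii) is a finitary relative of the entropy arguments for higher rank diagonal actions due to Einsiedler and Katok \cite{EK} and to Einsiedler and Lindenstrauss \cite{EL}. The telescoping over scales is in the spirit of Tao's entropy decrement argument \cite{Tao}. The proof does not use the results of these four papers.

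\subsection{Organization}
Section \ref{secbasic} fixes notation and proves a bilinear estimate. Section \ref{secprod} applies it to count small divisors with respect to product measures. The measure $\mu$ is constructed in Section \ref{secmu}. Step (ii) is carried out in Section \ref{seccancel}, and Theorem \ref{main} is proved in Section \ref{secproof}.

\section{Small divisors and basic facts}\label{secbasic}

From now on $\log$ has base two, $\ln$ is the natural logarithm, $e(t):=e^{2\pi it}$ and $\T:=\R/\Z$. For $v=(m,n_1,n_2)\in\Z^3$ and $n=(n_1,n_2)$, put
\[
\theta_v(\alpha):=n\cdot\alpha-m,\qquad r(n):=\max(1,|n_1|)\max(1,|n_2|).
\]
For $x\in[0,1)$, let $I_t(x)$ be the dyadic interval of length $2^{-t}$ containing $x$. Its left endpoint $x^{(t)}$ records the first $t$ binary digits of $x$.

Fix a smooth even function $\beta$ that equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$ and is non-increasing on $[0,\infty)$. Put $\omega(t):=\beta(t)-\beta(2t)$ and $\psi(t):=\omega(t)/t$. Then $\psi$ is odd, $|\psi|\leq2$, and $\psi$ is supported in $1/2\leq|t|\leq2$.

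\subsection{Lattice points}
We write $\lambda_i(\Gamma)$ for the successive minima of a lattice in the maximum norm. We often use that a convex body $C\subseteq\R^3$ containing a ball of radius $\gg\lambda_3(\Gamma)$ has $O(\mathrm{vol}(C)/\det\Gamma)$ points of $\Gamma$. Call $\alpha$ \emph{$(D,X)$-admissible} if $r(n)\|n\cdot\alpha\|\geq1/D$ for all $n\neq0$ with $r(n)\leq X$.

\begin{lemma}\label{count}
Let $N_1,N_2\geq1$, $\rho>0$, $D\geq100$ and $V:=\rho N_1N_2$. Let
\[
\cB:=\{v\in\Z^3:|\theta_v(\alpha)|\leq\rho,\ |n_1|\leq N_1,\ |n_2|\leq N_2\},
\]
and let $\Gamma$ be the lattice of all points $(\theta_v(\alpha)/\rho,n_1/N_1,n_2/N_2)$, so that $\det\Gamma=1/V$.
\begin{itemize}
\item[(i)] If $\alpha$ is $(D,4N_1N_2)$-admissible, then $\#\cB\ll1+DV$.
\item[(ii)] If $\alpha$ is $(D,N_1N_2/100)$-admissible and $V\geq D^3$, then $\#\cB\ll V$. If in addition $\rho\leq1$ and $N_1,N_2\geq(DV)^{1/3}$, then
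\[
\lambda_1(\Gamma)\geq(DV)^{-1/3},\qquad\lambda_3(\Gamma)\ll D^{2/3}V^{-1/3}.
\]
\item[(iii)] If $V=1$, then there are $O(\#\cB)$ points $z\in\Z^3$ with $\rho|z_0|\leq2$ and $N_i|z_i+\alpha_iz_0|\leq2$ for $i=1,2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The values of $\theta_v$ on $\cB$ are $(4DN_1N_2)^{-1}$-separated.

(ii) Assume first the additional hypotheses. A non-zero point of $\Gamma$ of norm less than $\lambda:=(DV)^{-1/3}$ would have $n\neq0$, $r(n)\leq\lambda^2N_1N_2$ and $r(n)|\theta_v|<1/D$, contrary to admissibility. This bounds $\lambda_1$. Minkowski's second theorem then bounds $\lambda_3$, and $\#\cB\ll V$ follows.

If $\rho>1$, the bound $\#\cB\ll V$ is trivial. In the remaining case we may suppose that $N_2<(DV)^{1/3}$, so $V':=\rho N_1\geq D$. The same argument shows that the planar sublattice $n_2=0$ has first minimum at least $(DV')^{-1/2}$, and hence second minimum $O(1)$. So each value of $n_2$ contributes $O(V')$ points.

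(iii) Take a non-negative Schwartz function $\phi$ with $\phi\geq1$ on $[-2,2]$ and $\hat\phi$ supported in $[-1,1]$. Apply Poisson summation to $\sum_z\phi(\rho z_0)\prod_i\phi(N_i(z_i+\alpha_iz_0))$.
\end{proof}

\subsection{A bilinear estimate}
For $\xi\in\R^3$ and $x\in\R^2$, write $\ell_\xi(x):=\xi_0+\xi_1x_1+\xi_2x_2$. Let
\[
\Omega:=\{\xi\in\R^3:|\xi_0|\leq10,\ 1/2\leq|\xi_1|,|\xi_2|\leq2\}.
\]
It is important that the coefficients in the next lemma are arbitrary.

\begin{lemma}\label{bilinear}
There is an absolute constant $\kappa>0$ with the following property. Let $\phi\in C_c^\infty(\R)$ be real with $\int\phi=0$, let $R$ be large, and let $\Gamma\subseteq\R^3$ be a lattice with $\lambda_3(\Gamma)\leq R^{-1/4}$. If $|c_\xi|\leq1$ and $u,w\in L^2(\R)$ are supported in $[-1,1]$, then
\[
\det\Gamma\cdot\bigg|\sum_{\xi\in\Gamma\cap\Omega}c_\xi\iint R\phi(R\ell_\xi(x))\,u(x_1)w(x_2)\,dx\bigg|\ll_\phi R^{-\kappa}\|u\|_2\|w\|_2.
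\]
\end{lemma}

\begin{proof}
Let $M_\xi$ be the operator on $L^2(\R)$ with kernel $R\phi(R\ell_\xi(x_1,x_2))$. Let $\varpi$ be $\det\Gamma$ times the counting measure on $\Gamma\cap\Omega$, which has mass $O(1)$, and put $M:=\int c_\xi M_\xi\,d\varpi$. Let $q$ be a large absolute integer and suppose that $\|w\|_2=1$. Since $\beta w=w$, the spectral theorem gives
\begin{equation}\label{trace}
\|Mw\|_2^{2q}\leq\langle(M^*M)^qw,w\rangle\leq\operatorname{tr}\big(\beta(M^*M)^q\beta\big).
\end{equation}
The last operator is positive, with a continuous compactly supported kernel, so its trace is the integral of the kernel along the diagonal.

Put $\gamma_\xi(t):=-(\xi_0+\xi_2t)/\xi_1$. The product $M_{\xi^1}^*M_{\xi^2}\cdots M_{\xi^{2q-1}}^*M_{\xi^{2q}}$ has a kernel of the form $\Psi(t-\lambda t'-\zeta)$, where $t'\mapsto\lambda t'+\zeta$ is the affine map $\gamma_{\xi^1}^{-1}\gamma_{\xi^2}\cdots\gamma_{\xi^{2q-1}}^{-1}\gamma_{\xi^{2q}}$. Up to a bounded factor, $\Psi$ is a convolution of bounded dilates of $R\phi(R\,\cdot)$. Thus $\int\Psi=0$, $|\Psi|\ll R$, and $\Psi$ is supported within $O(1/R)$ of the origin.

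Let $\sigma:=|1-\lambda|+1/R$. The contribution $\int\beta(t)^2\Psi((1-\lambda)t-\zeta)\,dt$ of this product vanishes unless $|\zeta|\ll\sigma$. It is $O(R^{-1}\sigma^{-2})$, trivially if $\sigma\leq2/R$ and by one integration by parts otherwise. Put $T:=R^{1/50}$. We shall prove that
\begin{equation}\label{smallball}
\varpi^{2q}\{|1-\lambda|\leq\sigma,\ |\zeta|\ll\sigma\}\ll\sigma/T,\qquad\forall\ 1/R\leq\sigma\leq1/T.
\end{equation}
On summing over dyadic $\sigma$, it follows that the trace in \eqref{trace} is $O(1/T+T^2/R)=O(1/T)$. This gives the lemma with $\kappa=1/(100q)$.

To prove \eqref{smallball}, put $\vartheta:=R^{-1/5}$ and $K:=\lfloor1/(\vartheta T)\rfloor\asymp\vartheta^{-9/10}$. Choose $b\in\Gamma$ with $b=(0,0,\vartheta)+O(R^{-1/4})$. Let $\varpi'$ be defined like $\varpi$, with $\Omega$ replaced by its $1/10$-neighbourhood. Then $\varpi$ is dominated by the distribution of $\xi+lb$, where $\xi$ has distribution $\varpi'$ and $l$ is uniform in $\{1,\dots,K\}$.

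The shifts by $lb$ change $\lambda$ and $\zeta$ by $O(1/T)$. Hence the unshifted $2q$-tuple must satisfy $|1-\lambda|,|\zeta|\ll1/T$. Once all its other entries are fixed, this confines $(\xi_0/\xi_1,\xi_2/\xi_1)$ for the last entry to a square of side $O(1/T)$. These tuples therefore have measure $O(T^{-2})$.

Fix one of them. After shifting, $\ln|\lambda|$ is a sum of $2q$ independent variables $\pm f(l)$, where
\[
f(t)=\ln|\xi_2+tb_2|-\ln|\xi_1+tb_1|,\qquad|f^{(r)}|\asymp\vartheta^r\ \text{ on }[0,K]\quad(1\leq r\leq6).
\]
Put $E(\tau):=K^{-1}|\sum_{l\leq K}e(\tau f(l))|$. If $|\tau|\vartheta$ is less than a small constant, the Kusmin--Landau inequality gives $E(\tau)\ll T/|\tau|$. For the remaining $|\tau|\leq R$, choose $2\leq r\leq6$ with $\Theta:=|\tau|\vartheta^r\in[\vartheta^{3/2},\vartheta^{1/2}]$. Van der Corput's $r$-th derivative test \cite[Theorems 5.9, 5.11 and 5.13]{Tit} gives
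\[
E(\tau)\ll\Theta^{1/(2^r-2)}+K^{-2^{2-r}}\Theta^{-1/(2^r-2)}\ll R^{-\kappa_0}
\]
for an absolute $\kappa_0>0$. Take $q\geq1/\kappa_0$. By Fourier inversion with a Fej\'er kernel, the probability that $|1-\lambda|\leq\sigma$ is
\[
\ll\sigma\int_{|\tau|\leq1/\sigma}\big(\min(1,T/|\tau|)+R^{-\kappa_0}\big)^{2q}\,d\tau\ll\sigma T.
\]
Multiplying by $T^{-2}$ proves \eqref{smallball}.
\end{proof}

\subsection{Cells and blocks}
We choose the following constants, in this order.
\begin{itemize}
\item $\eta:=1/200$ and $\epsilon:=\eta/100$.
\item $A$ is a sufficiently large absolute integer.
\item $c$ is any sufficiently small negative power of two.
\item $L_0$ is a sufficiently large power of two, depending on $c$.
\end{itemize}
Until the end of Section \ref{secmu}, implied constants do not depend on $c$ or $L_0$.

A \emph{cell} is a pair $k=(k_1,k_2)$ of non-negative integers. Its \emph{level} $L$ is the least power of two that is at least $\max(1,k_1,k_2)$. For a cell of level $L\geq L_0$, put
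\[
a=a(k):=2k_1+k_2,\quad b=b(k):=k_1+2k_2,\quad g:=A\log L,\quad\bg:=A^2\log L.
\]
The pair $(a,b)$ determines $k$, and $L/2<a,b\leq3L$. The rectangles $I_{a-g}\times I_{b-g}$ are the \emph{small boxes} of $k$, and the rectangles $I_{a-\bg}\times I_{b-\bg}$ are its \emph{large boxes}.

We partition the positive integers into consecutive \emph{blocks} $B_1=\{1\},B_2,\dots$ by cutting each $(2^t,2^{t+1}]$ into intervals of length $2^{\lfloor\eta t\rfloor}$.

\begin{definition}
A cell of level $L\geq L_0$ is \emph{interior} if $\bg\leq k_1,k_2<L-\log L$ and there are blocks $B_i\supseteq(a-\bg,a+\bg]$ and $B_j\supseteq(b-\bg,b+\bg]$. We then say that it \emph{belongs to the block pair} $(i,j)$.
\end{definition}

At level $L$, there are $O(L^{2-\eta}\log L)$ cells that are not interior, and $O(L^{2\eta})$ cells belong to each block pair. Define
\[
\cR:=\big\{\alpha\in[0,1)^2:r(n)\|n\cdot\alpha\|\geq(L_0+\log r(n))^{-4},\ \forall\ n\neq0\big\}.
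\]
Each $\alpha\in\cR$ is $(L^5,2^{20L})$-admissible for all $L\geq L_0$.

Let $V_k$ be the set of primitive $v\in\Z^3$ with $n_1>0$ and $2^{k_i-1}\leq|n_i|\leq2^{k_i+1}$ for $i=1,2$. A vector lies in at most nine of these sets. For an integer $0\leq h\leq6\log L$, put $\delta:=2^{-k_1-k_2-h}$ and $\alpha^k:=(\alpha_1^{(a+g)},\alpha_2^{(b+g)})$. Then
\begin{equation}\label{trunc}
|\theta_v(\alpha)-\theta_v(\alpha^k)|\leq2^{h-g+2}\delta,\qquad\forall\ v\in V_k.
\end{equation}
If the small box containing $\alpha$ meets $\cR$, define, for $z\in\T^3$,
\begin{align*}
X_{k,h}(\alpha)&:=\#\{v\in V_k:|\theta_v(\alpha^k)|\leq10\delta\},\\
F_{k,h}(\alpha,z)&:=\sum_{v\in V_k}\psi\Big(\frac{n_1}{2^{k_1}}\Big)\psi\Big(\frac{n_2}{2^{k_2}}\Big)\psi\Big(\frac{\theta_v(\alpha^k)}{\delta}\Big)e(v\cdot z).
\end{align*}
Otherwise let both be zero. We have $|F_{k,h}|\leq8X_{k,h}$, and Lemma \ref{count} (i) gives
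\begin{equation}\label{cap}
X_{k,h}(\alpha)\ll L^5,\qquad\forall\ \alpha\in\cR.
\end{equation}

Finally, we introduce local coordinates. Let $k$ be interior and $t\in\{g,\bg\}$, and suppose that a box $I_{a-t}\times I_{b-t}$ contains a point $\alpha^*\in\cR$. On this box put $x:=(2^{a-t}(\alpha_1-\alpha_1^*),2^{b-t}(\alpha_2-\alpha_2^*))\in[-1,1]^2$. Then
\begin{equation}\label{coord}
\theta_v(\alpha)/\delta=2^{t+h}\ell_\xi(x),\qquad\xi:=\big(2^{k_1+k_2-t}\theta_v(\alpha^*),\,2^{-k_1}n_1,\,2^{-k_2}n_2\big).
\end{equation}
As $v$ ranges over $\Z^3$, the points $\xi$ form a lattice $\Gamma$. By Lemma \ref{count} (ii),
\begin{equation}\label{minima}
\det\Gamma=2^{-t},\qquad\lambda_1(\Gamma)\geq(L^52^t)^{-1/3},\qquad\lambda_3(\Gamma)\leq(L^62^t)^{-1/4}.
\end{equation}
A vector counted by $X_{k,h}$ somewhere on the box has $\xi\in\Omega$. In particular, $X_{k,h}\ll2^g$ everywhere.

\section{Basic properties of product measures}\label{secprod}

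We first bound the number of pairs of small divisors coming from nearby cells. Given $h$, let $\Pi_{k,k'}(\alpha)$ be the number of pairs $v\neq v'$ such that $v$ is counted by $X_{k,h}(\alpha)$ and $v'$ by $X_{k',h}(\alpha)$.

\begin{lemma}\label{pairs}
Let $k,k'$ be interior cells of level $L$, possibly equal, with $|a-a'|,|b-b'|\leq2g$. Then the Lebesgue average of $\Pi_{k,k'}$ on any large box of $k$ is $O(\bg\,4^{-h})$.
\end{lemma}

\begin{proof}
We may assume that the box meets $\cR$. Use the coordinates \eqref{coord} of $k$ with $t=\bg$ for both vectors. Put $S:=2^{\bg}$, $M_i:=2^{k_i'-k_i}\in[2^{-2g},2^{2g}]$ and $M:=\max(M_1,M_2)$. A pair counted at $x$ satisfies
\[
\xi\in\Omega,\quad|\ell_\xi(x)|\ll\frac{2^{-h}}{S},\qquad|\xi_0'|\ll M,\quad|\xi_i'|\asymp M_i,\quad|\ell_{\xi'}(x)|\ll\frac{2^{-h}}{SM_1M_2}.
\]
Write $|\xi_1\xi_2'-\xi_2\xi_1'|=\sigma M$, so that $\sigma\ll1$, and put $\sigma_0:=S^{-1/10}$.
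\medskip

\emph{Case 1: $\sigma\geq\sigma_0$.} Restrict $\sigma$ to a dyadic range. There are $O(S)$ choices of $\xi$. For each of them, $\xi'$ lies in a convex body of volume $O(\sigma MM_1M_2)$ that contains a ball of radius $\gg\sigma_02^{-2g}$. By \eqref{minima}, there are $O(S\sigma MM_1M_2)$ choices of $\xi'$. The two strips meet in area $O(4^{-h}/(S^2M_1M_2\sigma M))$. So each of the $O(\bg)$ dyadic ranges contributes $O(4^{-h})$.
\medskip

\emph{Case 2: $\sigma<\sigma_0$.} Suppose that such a pair is counted at $x$. Since $v,v'$ are distinct and primitive with $n_1,n_1'>0$, they are linearly independent. Their images under $\zeta\mapsto(\sigma_0S\ell_\zeta(x),\zeta_1,\zeta_2)$ span a parallelogram of area $O(\sigma_02^{4g})$. By Minkowski's theorem, there is a non-zero $\zeta\in\Gamma$ with
\[
|\zeta_1|,|\zeta_2|\ll\lambda:=\sigma_0^{1/2}2^{2g},\qquad|\ell_\zeta(x)|\ll\lambda/(\sigma_0S).
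\]
The last bound is much smaller than $\lambda_1(\Gamma)$, so $\max(|\zeta_1|,|\zeta_2|)\asymp|\zeta|$. By \eqref{minima}, there are $O(\rho^3L^5S)$ non-zero lattice points with $|\zeta|\asymp\rho$. Each confines $x$ to a strip of area $O(\lambda/(\sigma_0S\rho))$. Summing over dyadic $\rho\ll\lambda$, we find that Case 2 occurs on a set of area $O(L^5\lambda^3/\sigma_0)$. Since $\Pi_{k,k'}\ll2^{2g}$, it contributes $O(L^52^{8g}S^{-1/20})$. This is $O(4^{-h})$ when $A$ is large.
\end{proof}

Let $P,Q$ be probability measures on $[0,1)$, let $\Lambda\geq1$, and let $k$ be an interior cell. Define the \emph{$\Lambda$-cutoffs} by
\[
u_k(\alpha_1):=\one\big[P(I_{a+\bg}(\alpha_1))\leq\Lambda2^{-2\bg}P(I_{a-\bg}(\alpha_1))\big],
\]
and by the same formula for $w_k(\alpha_2)$, with $Q,b$ in place of $P,a$. A function $\phi:[0,1)^2\to[0,1]$ is \emph{split} for $k$ if on each small box of $k$ it has the form $\phi_1(\alpha_1)\phi_2(\alpha_2)$ with $0\leq\phi_1,\phi_2\leq1$.

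\begin{proposition}\label{prod}
There is an absolute constant $C_1$ such that the following holds for all $P,Q$, all $\Lambda\leq L^{20}$, all interior cells $k$ of level $L$ and all $0\leq h\leq6\log L$. The integrals are with respect to $P\times Q$.
\begin{itemize}
\item[(i)] If $\phi$ is split for $k$, then $\int X_{k,h}u_kw_k\phi\leq C_12^{-h}\int\phi+L^{-50}$.
\medskip
\item[(ii)] For every $z\in\T^3$, we have $\big|\int F_{k,h}(\cdot,z)u_kw_k\big|\leq L^{-50}$.
\medskip
\item[(iii)] Let $\Lambda=L^\eta$, let $\cK$ be a set of at most $L^{3\eta}$ interior cells of level $L$, and put $Z:=\sum_{k\in\cK}X_{k,h}u_kw_k$. Then
\[
\int Z\,\one[Z>\tau]\ll L^{9\eta}4^{-h}\tau^{-1}+L^{-5},\qquad\forall\ \tau\geq18.
\]
\end{itemize}
\end{proposition}

\begin{proof}
(i) Fix a small box $I\times J$ that meets $\cR$, and let $\bar I\times\bar J$ be the large box containing it. Spread the measures $u_k\phi_1P$ on $I$ and $w_k\phi_2Q$ on $J$ uniformly over the intervals $I_{a+\bg}$ and $I_{b+\bg}$, respectively. This does not change the integral. In the coordinates \eqref{coord} with $t=g$, the new measures have densities $u,w$ with
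\[
\|u\|_2\|w\|_2\leq\Lambda^2P(\bar I)Q(\bar J)\frac{|I||J|}{|\bar I||\bar J|}.
\]
These bounds add up to at most $\Lambda^2$ over all small boxes.

Put $R:=2^{g+h}$, $R_i:=2^{-i-4}R$ and $\psi_0(t):=\beta(t)-\beta(t/2)/2$, so that $\int\psi_0=0$. Choose $i_*$ with $R_{i_*}\asymp R^{1/4}$. By \eqref{trunc} and telescoping,
\[
X_{k,h}\leq\sum_{\xi\in\Gamma\cap\Omega}\beta(R_0\ell_\xi)=\frac1{R_0}\sum_{\xi\in\Gamma\cap\Omega}\Big(R_{i_*}\beta(R_{i_*}\ell_\xi)+\sum_{0\leq i<i_*}R_i\psi_0(R_i\ell_\xi)\Big).
\]
For each $x$, the first term involves the lattice points in a slab of width $\asymp R^{-1/4}\geq\lambda_3(\Gamma)$. It is therefore $O(2^g/R)=O(2^{-h})$ pointwise. Lemma \ref{bilinear} applies to each of the other terms. In total they contribute $O(g\Lambda^2R^{-\kappa/4})$, which is at most $L^{-50}$ for large $A$.

(ii) By \eqref{trunc}, replacing $\alpha^k$ by $\alpha$ in $F_{k,h}$ costs $O(2^{h-g}X_{k,h})$. By the proof of (i), the integral of this error is $O(2^{-g})$. Now apply Lemma \ref{bilinear} as above, with the function $\psi$ and the parameter $R$.

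(iii) Write $Z_k:=X_{k,h}u_kw_k$ and $\Pi^*_{k,k'}:=\Pi_{k,k'}u_kw_ku_{k'}w_{k'}$. If $|a-a'|,|b-b'|\leq2g$, then $\Pi_{k,k'}$ is constant on the rectangles $I_{a+\bg}\times I_{b+\bg}$, and Lemma \ref{pairs} gives $\int\Pi^*_{k,k'}\ll\Lambda^2\bg\,4^{-h}$.

Otherwise we may suppose by symmetry that $a'<a-2g$. On each small box of $k$, the function $X_{k',h}$ then depends only on $\alpha_2$. Hence $L^{-10}\min(Z_{k'},L^{10})$ is split for $k$, and two applications of (i) give $\int Z_k\min(Z_{k'},L^{10})\ll4^{-h}$.

If $Z>\tau$, then $\sum_{k,k'}\Pi^*_{k,k'}\geq Z(Z-9)\geq Z\tau/2$. So the set on which all $Z_k\leq L^{10}$ contributes $O(L^{9\eta}4^{-h}/\tau)$. On its complement we have $Z\leq2L^{3\eta-10}\sum_k\Pi^*_{k,k}$, whose integral is $O(L^{-5})$.
\end{proof}

\section{A measure that avoids the smallest divisors}\label{secmu}

\subsection{The construction}
The following lemma deletes a thin set from a product measure without changing either marginal.

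\begin{lemma}\label{copula}
Let $P,Q$ be probability measures on finite sets, and let $E$ be a subset of the product. Suppose that every section of $E$, in either direction, has measure at most $\gamma\leq1/6$. Then there is a function $\varrho$ that vanishes on $E$, satisfies $|\varrho-1|\leq6\gamma$ off $E$, and has $\int\varrho\,dP\equiv1$ and $\int\varrho\,dQ\equiv1$.
\end{lemma}

\begin{proof}
Put $\mathsf{A}f:=\int f\,dP+\int f\,dQ-\iint f\,dP\,dQ$. Then $\mathsf{A}^2=\mathsf{A}$, the functions $f$ and $\mathsf{A}f$ have the same two marginal integrals, and $\|\mathsf{A}(\one_Ef)\|_\infty\leq3\gamma\|f\|_\infty$. The function $f:=\sum_{t\geq0}(\mathsf{A}\one_E)^t1$ satisfies $|f-1|\leq6\gamma$ and $\mathsf{A}(\one_{E^c}f)=f-\mathsf{A}(\one_Ef)=1$. Take $\varrho:=\one_{E^c}f$.
\end{proof}

Let $\mathsf{x}_i$ and $\mathsf{y}_j$ be the words formed by the digits of $\alpha_1$ in $B_i$ and of $\alpha_2$ in $B_j$. We define the law $\mu_{i,j}$ of $(\mathsf{x}_{\leq i},\mathsf{y}_{\leq j})$ by induction on $i+j$. It is uniform if $ij=0$.

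Otherwise, fix $(\mathsf{x}_{<i},\mathsf{y}_{<j})$. Let $P=P_{ij}$ be the conditional law of $\mathsf{x}_i$ under $\mu_{i,j-1}$, and let $Q=Q_{ij}$ be that of $\mathsf{y}_j$ under $\mu_{i-1,j}$. (On null events we take them to be uniform.) We view $P,Q$ as measures on $[0,1)$ by making the later digits uniform. Put
\[
h_0=h_0(L):=\log(L/c).
\]
For each cell $k$ of level $L\geq16L_0$ that belongs to $(i,j)$, take the $L^{20}$-cutoffs of $P,Q$ and let
\[
E_k^0:=\{X_{k,h_0}u_kw_k\geq1\}.
\]
In each small box $I\times J$ of $k$, call $\alpha_1\in I$ \emph{heavy} if the corresponding section of $E_k^0\cap(I\times J)$ has $Q$-measure greater than $2C_12^{-h_0}Q(J)$. Define heavy $\alpha_2\in J$ symmetrically. Let $E_k$ consist of the points of $E_k^0$ with neither coordinate heavy. This set has three properties.
\begin{itemize}
\item[(E1)] It depends only on $\alpha_1^{(a+\bg)}$ and $\alpha_2^{(b+\bg)}$.
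\item[(E2)] In each small box, all its sections have relative measure at most $2C_1c/L$.
\item[(E3)] $(P\times Q)(E_k^0\setminus E_k)\leq4L^{-50}$.
\end{itemize}
To see (E3), let $\phi$ indicate that $\alpha_1$ is heavy. This function is split, and $\int_{E_k^0}\phi\geq2C_12^{-h_0}\int\phi$. Proposition \ref{prod} (i) therefore gives $\int_{E_k^0}\phi\leq2L^{-50}$. The same holds for $\alpha_2$.

Apply Lemma \ref{copula} to $\bigcup_kE_k$, with $\gamma=\gamma_{ij}$ the sum of the bounds in (E2). This gives a function $\varrho_{ij}\leq2$. We declare the conditional law of $(\mathsf{x}_i,\mathsf{y}_j)$ to be $\varrho_{ij}\cdot(P\times Q)$. Then $\mu_{i,j}$ extends both $\mu_{i,j-1}$ and $\mu_{i-1,j}$. These laws thus define a probability measure $\mu$ on $[0,1)^2$.

Both marginals of $\mu$ are Lebesgue measure, and $\mu$ agrees with Lebesgue measure on dyadic squares of side $2^{-8L_0}$. The density of $\mu_{i,j}$ is $\prod_{i'\leq i,\,j'\leq j}\varrho_{i'j'}$. The cells of level $L$ contribute $O(cL)$ to $\sum\gamma_{ij}$, and so
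\begin{equation}\label{frostman}
\mu\big(I_t(\alpha_1)\times I_t(\alpha_2)\big)\leq2^{-(2-O(c))t},\qquad\forall\ t\geq1.
\end{equation}

\subsection{Sparse sets have small measure}
The estimate \eqref{frostman} has a local form, in which one coordinate is held fixed.

\begin{lemma}\label{sparse}
Let $L\geq L_0$, and let $L/4\leq a_1<a_2\leq4L$ with $a_2-a_1\leq2\bg$. Let $f$ be a Borel function of $(\alpha_1^{(a_2)},\alpha_2)$ with values in $[0,1]$. Suppose that, for every $\alpha_2$, its Lebesgue average over each interval $I_{a_1}$ is at most $p$. Then
\[
\int f\,d\mu\ll L^\epsilon p^{1-\epsilon}.
\]
The same holds with the coordinates exchanged.
\end{lemma}

\begin{proof}
We may assume that $p\leq1$. Put $q:=2/\epsilon$, and suppose first that $(a_1,a_2]\subseteq B_i$. Only $O(L^{1-\eta})$ indices $j$ have $\varrho_{ij}\not\equiv1$, and each has $\gamma_{ij}\ll\gamma:=L^{2\eta-1}$. Let $\varrho_j'$ be the conditional expectation of $\varrho_{ij}$, with respect to $P_{ij}$, given $\alpha_1^{(a_2)}$. Since $P_{i,j+1}=\varrho_{ij}P_{ij}$, we have
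\[
\int f\,d\mu=\int f\prod_j\varrho_j'\,d\mu_0.
\]
Here $\mu_0$ gives $(\mathsf{x}_{<i},\alpha_2)$ its law under $\mu$ and makes $\mathsf{x}_i$ uniform and independent of it. Under $\mu_0$, the conditional law of $\mathsf{y}_j$ given $(\mathsf{x}_{\leq i},\mathsf{y}_{<j})$ is $Q_{ij}$.

Split the set deleted in the block pair $(i,j)$ into three parts. Let $E^-$ be the union of the $E_k$ with $a+\bg\leq a_1$, and let $E^+$ be the union of those with $a-g\geq a_2$, where $a,g,\bg$ are the parameters of $k$. Let $E^\circ$ be the union of the other $O(L^\eta\log L)$ sets. By (E1), the function
\[
\tilde\varrho_j:=\frac{1-\one_{E^-}}{\int(1-\one_{E^-})\,dQ_{ij}}
\]
depends on $\alpha_1$ only through $\alpha_1^{(a_1)}$. Write $\varrho_j'=z_j\tilde\varrho_j$, taking $z_j=1$ on $E^-$ and on $P_{ij}$-null intervals. Both $\varrho_j'$ and $\tilde\varrho_j$ have $Q_{ij}$-mean one.

By (E2), the set $E^+$ has conditional $P_{ij}$-probability $O(\gamma)$ given $\alpha_1^{(a_2)}$. Hence $0\leq z_j\leq2$ and $|z_j-1|\leq n_j+O(\gamma)$, where $n_j\in[0,1]$ is the corresponding conditional probability of $E^\circ$. Again by (E2), we have $\int n_j\,dQ_{ij}\ll cL^{\eta-1}\log L$. Since $z^q\leq1+q(z-1)+O((z-1)^2)$ on $[0,2]$, it follows that
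\[
\int\tilde\varrho_jz_j^q\,dQ_{ij}\leq1+O(cL^{\eta-1}\log L+\gamma^2).
\]
Integrate out the words $\mathsf{y}_j$ one at a time, starting from the last. We find that $\tilde\mu:=\prod_j\tilde\varrho_j\cdot\mu_0$ is a probability measure and that $\int\prod_jz_j^q\,d\tilde\mu\ll L^{O(c)}$. For small $c$, H\"older's inequality gives
\begin{equation}\label{holder}
\int f\,d\mu\ll L^{\epsilon/2}\Big(\int\bar f\,d\tilde\mu\Big)^{1-\epsilon/2},
\end{equation}
where $\bar f\leq p$ is the average of $f$ over $I_{a_1}$. This proves the lemma in this case.

Otherwise $(a_1,a_2]$ meets two blocks, separated at $a_*$. Apply \eqref{holder} to $(a_*,a_2]$. Here $E^-=\emptyset$, so $\int\bar f\,d\tilde\mu=\int\bar f\,d\mu$. Then apply \eqref{holder} to $\bar f$ and $(a_1,a_*]$.
\end{proof}

We shall often use the following consequence. Let $L/2<a\leq3L$, and let $\pi$ be a probability vector on binary words of length $2\bg$ that depends measurably on $(\alpha_1^{(a-\bg)},\alpha_2)$. At most a proportion $1/\Lambda$ of its entries exceed $\Lambda2^{-2\bg}$. Hence
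\begin{equation}\label{ratio}
\mu\big\{\pi\big(\text{digits of $\alpha_1$ in }(a-\bg,a+\bg]\big)>\Lambda2^{-2\bg}\big\}\ll L^\epsilon\Lambda^{-1+\epsilon}.
\end{equation}
This applies to the cutoffs of $P_{ij}$ and, symmetrically, to those of $Q_{ij}$. Combining it with (E3), we obtain
\begin{equation}\label{top}
\mu\{X_{k,h_0}\geq1\}\ll L^{-19}\qquad\text{for interior $k$ of level $L\geq16L_0$.}
\end{equation}

\begin{lemma}\label{crude}
We have $\mu(\cR)=1-O(1/L_0)$. Moreover, for every cell $k$ of level $L\geq L_0$ and every $0\leq h\leq6\log L$,
\[
\int_\cR X_{k,h}\,d\mu\ll L^{12\epsilon}2^{-h}.
\]
\end{lemma}

\begin{proof}
Let $\cR_k\supseteq\cR$ be defined by those inequalities of $\cR$ that have $r(n)<2^{k_1+k_2}$. Let $Y(\alpha)$ be the number of $v\in V_k$ with $|\theta_v(\alpha^k)|\leq10\delta$ if the segment $I_{a-g}(\alpha_1)\times\{\alpha_2\}$ meets $\cR_k$, and zero otherwise. By Lemma \ref{count} (ii), only $O(2^g)$ vectors are counted on such a segment. Each is counted on a proportion $O(2^{-g-h})$ of it. So $Y$ has average $O(2^{-h})$ on every segment. Lemma \ref{sparse}, applied to $\min(1,L^{-5}Y)$, gives
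\begin{equation}\label{Ybound}
\int\min(Y,L^5)\,d\mu\ll L^{12\epsilon}2^{-h}.
\end{equation}
By \eqref{cap}, the second assertion follows.

If $\alpha\notin\cR$, take a violating $n$ with $r(n)$ minimal. The case $n_1n_2=0$ has measure $O(L_0^{-3})$, because the marginals are Lebesgue. The case $|n_1|,|n_2|\leq2^{L_0}$ has measure $O(L_0^{-2})$, because $\mu$ agrees with Lebesgue measure at scale $2^{-8L_0}$. In the remaining case, the cell $k_i:=\lfloor\log|n_i|\rfloor$ has level $L\geq L_0$. By minimality, $\alpha\in\cR_k$ and the corresponding vector $v$ is primitive. Thus $Y\geq1$ for $2^h=(L/2)^4$. Summing \eqref{Ybound} over the $O(L^2)$ cells of each level gives $O(1/L_0)$.
\end{proof}

\subsection{The distribution of the remaining divisors}
For $0\leq h\leq h_0$, put
\[
\tau_h:=18\cdot2^{(h_0-h)/10}.
\]
Note that $2^h\tau_h\geq L^{1/10}$. In sums at level $L$, the index $k$ runs over the cells of that level, and $0\leq h\leq6\log L$.

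\begin{proposition}\label{mass}
For each level $L\geq16L_0$, there is a decomposition $X_{k,h}=X'_{k,h}+X''_{k,h}$ into non-negative functions, with $X'_{k,h}=0$ unless $k$ is interior and $h\leq h_0$, such that:
\begin{itemize}
\item[(i)] $\int_\cR\sum_{k,h}2^hX''_{k,h}\,d\mu\ll L^{2-\eta/3}$.
\medskip
\item[(ii)] For $h\leq h_0$, the sum of $X'_{k,h}$ over any block pair is at most $\tau_h$.
\medskip
\item[(iii)] There is a set $\cG_L$, with $\mu(\cG_L)=1-O(1/L)$, on which
\[
\sum_{a(k)\in T,\ b(k)\in\cJ}X'_{k,h}\ll2^{-h}|T||\cJ|+\tau_h|\cI|
\]
for all $h\leq h_0$, all intervals $\cI,\cJ\subseteq(L/2,3L]$ that are unions of blocks, and all $T\subseteq\cI$. The same holds with $a$ and $b$ exchanged.
\end{itemize}
\end{proposition}

\begin{proof}
Let $k$ belong to $(i,j)$, let $h\leq h_0$, and take the $L^\eta$-cutoffs of $P_{ij},Q_{ij}$. Let $U_{k,h}$ be the set of $\alpha_1$ with $\int X_{k,h}u_kw_k\,dQ_{ij}>2C_12^{-h}$, and put
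\[
X^*_{k,h}:=X_{k,h}u_kw_k\one[\alpha_1\notin U_{k,h}].
\]
Define $X'_{k,h}:=X^*_{k,h}$ if the sum of these quantities over the block pair is at most $\tau_h$, and $X'_{k,h}:=0$ otherwise. Then (ii) holds.
\medskip

\noindent$\bullet$ \emph{Proof of (i).} By Lemma \ref{crude}, the cells that are not interior contribute $O(L^{2-\eta/2})$. For interior cells and $h>h_0$, use $X_{k,h}\leq X_{k,h_0}$ with \eqref{cap} and \eqref{top}; the contribution is $O(1)$.

For the other terms, recall that $\varrho_{ij}\leq2$. Let $\bar u_k,\bar w_k$ be the $L^{20}$-cutoffs. Then
\[
1-u_kw_k\leq(1-\bar u_k\bar w_k)+\bar u_k\bar w_k(1-u_k)+\bar u_k\bar w_k(1-w_k).
\]
Use \eqref{cap} for the first term and Proposition \ref{prod} (i) for the other two. With \eqref{ratio}, this gives $\int_\cR X_{k,h}(1-u_kw_k)\,d\mu\ll2^{-h}L^{-\eta/2}$. Discarding $U_{k,h}$ costs $O(L^{-50})$ per cell, as in the proof of (E3). By Proposition \ref{prod} (iii), the truncation at $\tau_h$ costs, after multiplication by $2^h$, at most $O(L^{9\eta-1/10})$ per block pair. Summing these estimates proves (i).
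\medskip

\noindent$\bullet$ \emph{Proof of (iii).} It is enough to treat $\cI=B_i$. Fix $T$, and let $Z_j$ be the sum of $X'_{k,h}$ over the cells of $(i,j)$ with $a(k)\in T$. This is a function of $(\mathsf{x}_{\leq i},\mathsf{y}_{\leq j})$ with values in $[0,\tau_h]$. Given $(\mathsf{x}_{\leq i},\mathsf{y}_{<j})$, its mean is at most $m_j:=4C_12^{-h}|T||B_j|$. So the conditional mean of $\exp(Z_j/\tau_h)$ is at most $\exp(2m_j/\tau_h)$. By Markov's inequality,
\[
\mu\Big\{\sum_{B_j\subseteq\cJ}Z_j>8C_12^{-h}|T||\cJ|+2\tau_h|B_i|\Big\}\leq e^{-2|B_i|}.
\]
There are $2^{|B_i|}$ choices of $T$ and $L^{O(1)}$ choices of $(i,\cJ,h)$. Since $|B_i|\asymp L^\eta$, a union bound gives the estimate.

For the exchanged statement, we also discard from $X^*_{k,h}$ those $\alpha_2$ with $\int X_{k,h}u_kw_k\,dP_{ij}>2C_12^{-h}$. This costs another $O(L^{-50})$ per cell in (i), and the argument is then symmetric.
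\end{proof}

\section{Uniform cancellation}\label{seccancel}

From now on implied constants may depend on $c$. At level $L$, put
\[
S_L(\alpha,z):=\sum_{k,h}2^hF_{k,h}(\alpha,z).
\]
Proposition \ref{mass} and the triangle inequality give the bound $L^2\log L$ for this sum. The next result removes the logarithm.

\begin{theorem}\label{cancel}
For $\mu$-almost every $\alpha\in\cR$, we have $\sup_{z\in\T^3}|S_L(\alpha,z)|\ll L^2$ for all sufficiently large levels $L$.
\end{theorem}

We deduce it from the following statement about averages.

\begin{claim}\label{claim}
There is a constant $C_2$ such that the following holds for large $L$. Let $\nu\leq4(\log L)^2\mu$ be a probability measure concentrated on $\cR\cap\cG_L$, and let $z:[0,1)^2\to\T^3$ be measurable. Then
\[
\Big|\int S_L(\alpha,z(\alpha))\,d\nu\Big|\leq C_2L^2.
\]
\end{claim}

Indeed, suppose that $\sup_z|S_L|>2C_2L^2$ on a subset of $\cR\cap\cG_L$ of measure at least $(\log L)^{-2}$. Choose a witness $z(\alpha)$ measurably from a countable dense set. For some $\sigma\in\{\pm1,\pm i\}$, we have $\mathrm{Re}(\sigma S_L)>C_2L^2$ on at least a quarter of this subset. Conditioning $\mu$ on that part contradicts the claim. Since $L$ runs over powers of two, the Borel--Cantelli lemma gives Theorem \ref{cancel}.

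For the rest of the section we fix $L$, $\nu$ and $z$. Entropy $H$ and mutual information $I$ are taken with respect to $\nu$, using natural logarithms.

\subsection{An entropy inequality}
Let $\cD$ be the set of integer pairs $(a,b)$ with $a\leq2b$, $b\leq2a$ and $a+b\leq10L$. For $(a,b)\in\cD$ and an integer $u\geq0$, define a norm on $\R^3$ by
\[
|\zeta|_{a,b,u}:=2^{(u-a-b)/3}\max\big(|\zeta_0|,\ 2^a|\zeta_1+\alpha_1^{(a)}\zeta_0|,\ 2^b|\zeta_2+\alpha_2^{(b)}\zeta_0|\big).
\]
Its unit ball has volume $8\cdot2^{-u}$. Replacing the truncations by $\alpha_1,\alpha_2$ changes the norm by a factor of at most two. By Lemma \ref{count} (i) and (iii),
\begin{equation}\label{mult}
\#\{\zeta\in\Z^3:|\zeta|_{a,b,0}\leq1\}\ll L^5,\qquad\forall\ \alpha\in\cR.
\end{equation}
For each value of $(\alpha_1^{(a)},\alpha_2^{(b)})$, fix a maximal $1/L$-separated subset of $\T^3$ in the quotient metric. Let $Y_{a,b,u}$ be the point of this net nearest to $z(\alpha)$, with ties broken by a fixed rule. Define
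\[
\sfH(a,b,u):=H\big(Y_{a,b,u}\mid\alpha_1^{(a)},\alpha_2\big),\qquad
\Delta_1(a,b,u):=I\big(Y_{a,b,u};\alpha_1^{(a+u)}\mid\alpha_1^{(a)},\alpha_2\big).
\]
Define $\Delta_2$ by exchanging the coordinates, and put $\Delta:=\Delta_1+\Delta_2$.

\begin{lemma}\label{budget}
As $u$ runs over the powers of two in $[L^{1/3},L]$, we have
\[
\sum_u\frac1u\sum_{(a,b)\in\cD}\Delta(a,b,u)\ll L^2.
\]
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $\Delta_1$. By \eqref{mult}, a ball of radius $1/(2L)$ in $\T^3$ has Haar measure $\gg2^{-u}L^{-8}$. This bounds the size of the net, and so
\begin{equation}\label{linear}
0\leq\Delta_1(a,b,u)\leq\sfH(a,b,u)\ll u+\log L.
\end{equation}

Suppose that $(a,b)$, $(a+u,b)$, $(a,b+u)$ and $(a+u,b+u)$ all lie in $\cD$. Write $|\cdot|_1$, $|\cdot|_2$, $|\cdot|_3$ for the norms with parameters
\[
(a+u,b,u),\qquad(a,b+u,u),\qquad(a+u,b+u,2u),
\]
and $Y_1,Y_2,Y_3$ for the corresponding variables. The three norms have the same prefactor. Hence $|\cdot|_3\asymp\max(|\cdot|_1,|\cdot|_2)$, and $|\cdot|_{a,b,0}\ll\min(|\cdot|_1,|\cdot|_2)$.

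Fix $\alpha_1^{(a+u)}$, $\alpha_2$, $Y_1$ and $Y_2$, and fix one value $z^*$ of $z$ compatible with them. For any other compatible value, $z-z^*$ has lifts $\zeta,\zeta'\in\R^3$ with $|\zeta|_1,|\zeta'|_2\leq2/L$. By \eqref{mult}, the integer vector $\zeta-\zeta'$ has $O(L^5)$ possible values. Once it is fixed, $\zeta$ ranges over a set of diameter $O(1/L)$ in both $|\cdot|_1$ and $|\cdot|_2$, and so also in $|\cdot|_3$. Such a set is compatible with $O(1)$ values of $Y_3$. Thus $Y_3$ has $O(L^5)$ possible values.

Now take entropies conditional on $(\alpha_1^{(a+u)},\alpha_2)$. For $Y_2$, this conditions on $u$ more digits than in the definition of $\sfH$. We obtain
\[
\sfH(a+u,b+u,2u)\leq\sfH(a+u,b,u)+\sfH(a,b+u,u)-\Delta_1(a,b+u,u)+O(\log L).
\]
Put $\Phi(u):=u^{-1}\sum_\cD\sfH(a,b,u)$. Sum the last inequality over $(a,b)$, using \eqref{linear} for the $O(Lu)$ points near the boundary of $\cD$. This gives
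\[
\frac1u\sum_\cD\Delta_1(a,b,u)\leq2\Phi(u)-2\Phi(2u)+O\Big(Lu+\frac{L^2\log L}{u}\Big).
\]
The sum over $u$ telescopes, and $0\leq\Phi(u)\ll L^2$ by \eqref{linear}.
\end{proof}

\subsection{Proof of Claim \ref{claim}}
Call an error \emph{negligible} if its total contribution to $\int S_L\,d\nu$, summed over all $k$ and $h$, is $O(L^2)$. By Proposition \ref{mass} (i), errors of size $O(X''_{k,h})$ are negligible. So we may restrict to interior cells and to $h\leq h_0$. For such $h$, put
\[
t:=h_0-h,\qquad\tau:=\tau_h\asymp2^{t/10},\qquad s:=2^{-10-\lfloor t/2\rfloor}L.
\]
Then $s\geq L^{1/3}$ and
\begin{equation}\label{scales}
2^h\ll2^{-t/2}s.
\end{equation}

Partition $(L/2,3L]^2$ into dyadic squares $\cI\times\cJ$ of side $s$. Call those containing $(a(k),b(k))$ for some cell of level $L$ the \emph{patches}. Their sides are unions of blocks. By Proposition \ref{mass} (iii) and \eqref{scales}, for every patch and every $T\subseteq\cI$,
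\begin{equation}\label{rows}
2^h\sum_{a(k)\in T,\ b(k)\in\cJ}X'_{k,h}\ll s|T|+2^{-2t/5}s^2\qquad\text{on }\cG_L.
\end{equation}
There are $O(L/s)$ patches whose translate by $(-s,-s)$ is not contained in $\cD$. By \eqref{rows} they contribute $O(Ls)$, which is negligible.

For any other patch, choose $(a_0,b_0)$ in this translate so as to minimize $\Delta(a_0,b_0,8s)$. Write $\Delta^*$ for the minimum and $Y:=Y_{a_0,b_0,8s}$. The translates are disjoint, and each $s$ comes from at most two values of $h$. Lemma \ref{budget} therefore gives
\begin{equation}\label{spent}
\sum_h\ \sum_{\text{patches}}s\,\Delta^*\ll L^2.
\end{equation}
\medskip

\noindent$\bullet$ \emph{Replacing $z$ by $Y$.} A cell of the patch has $0<a-a_0,b-b_0\leq2s$. Put $\rho:=2^{(8s-a_0-b_0)/3}$. Since $k_1=(2a-b)/3$ and $k_2=(2b-a)/3$, a vector counted by $X_{k,h}$ satisfies $|\theta_v(\alpha)|\leq\rho$, $|n_1|\leq2^{a_0}\rho$ and $|n_2|\leq2^{b_0}\rho$. The identity
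\[
v\cdot\zeta=-\theta_v(\alpha)\zeta_0+n_1(\zeta_1+\alpha_1\zeta_0)+n_2(\zeta_2+\alpha_2\zeta_0)
\]
shows that $|v\cdot\zeta|\ll|\zeta|_{a_0,b_0,8s}$. Hence $F_{k,h}(\alpha,z)=F_{k,h}(\alpha,Y)+O(X_{k,h}/L)$. By \eqref{rows}, the error is negligible.
\medskip

\noindent$\bullet$ \emph{Inserting the cutoffs.} For a block pair $(i,j)$ in the patch, let $P,Q$ now be the conditional laws under $\nu$ of $\alpha_1$ and $\alpha_2$, given $(Y,\mathsf{x}_{<i},\mathsf{y}_{<j})$. Let $u_k,w_k$ be their $\Lambda$-cutoffs, with $\Lambda:=L^\eta$.

Fix $a\in\cI$ such that $(a-\bg,a+\bg]$ lies in a block, and let $\mathsf{w}$ be the word formed by these digits of $\alpha_1$. Let $\pi_j$, $\pi_\infty$ and $\pi_*$ be the conditional laws of $\mathsf{w}$ given, respectively,
\[
(\alpha_1^{(a-\bg)},Y,\mathsf{y}_{<j}),\qquad(\alpha_1^{(a-\bg)},Y,\alpha_2),\qquad(\alpha_1^{(a-\bg)},\alpha_2).
\]
Put $p:=2^{-2\bg}$, and call $a$ \emph{bad} if $\pi_j(\mathsf{w})>\Lambda p$ for some $j$. If $u_k=0$, then $a(k)$ is bad. When $a$ is bad, one of the following occurs.
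\begin{itemize}
\item[(a)] $\pi_*(\mathsf{w})>\Lambda^{1/3}p$. By \eqref{ratio} and $\nu\leq4(\log L)^2\mu$, this has probability $O(L^{-\eta/4})$.
\medskip
\item[(b)] $\pi_\infty(\mathsf{w})>\Lambda^{1/3}\pi_*(\mathsf{w})$. The variable $\iota:=\ln(\pi_\infty(\mathsf{w})/\pi_*(\mathsf{w}))$ has mean $\Delta_a:=I(\mathsf{w};Y\mid\alpha_1^{(a-\bg)},\alpha_2)$, and $e^{-\iota}$ has mean at most one. Markov's inequality for $\iota-1+e^{-\iota}\geq0$ bounds the probability of this event by $O(\Delta_a/\log L)$.
\medskip
\item[(c)] $\pi_\infty(\mathsf{w})\leq\Lambda^{2/3}p$ and $\sup_j\pi_j(\mathsf{w})>\Lambda p$. For each fixed word $\mathsf{v}$, the sequence $\pi_j(\mathsf{v})$ is a martingale. By Doob's inequality, the probability of this event is at most
\[
\sum_{\mathsf{v}}\Lambda^{2/3}p\cdot\nu\{\sup_j\pi_j(\mathsf{v})>\Lambda p\}\leq\Lambda^{-1/3}.
\]
\end{itemize}
Each digit position lies in at most $2\bg$ of these words, so the chain rule gives $\sum_a\Delta_a\leq2\bg\Delta^*$. Since $\bg\ll\log L$, the expected number of bad $a$ is $O(\Delta^*+sL^{-\eta/4})$. Apply \eqref{rows} with $T$ the set of bad $a$, and argue in the same way for the second coordinate. We obtain
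\[
2^h\int\sum_{k\text{ in the patch}}X'_{k,h}(1-u_kw_k)\,d\nu\ll s\Delta^*+(L^{-\eta/4}+2^{-2t/5})s^2.
\]
By \eqref{spent}, inserting the factors $u_kw_k$ causes a negligible error.
\medskip

\noindent$\bullet$ \emph{Comparison with a product measure.} Let $\cK$ be the set of cells of level $L$ that belong to $(i,j)$. Put
\[
Z:=\sum_{k\in\cK}X_{k,h}u_kw_k,\qquad\Psi_{ij}:=\one[Z\leq2\tau]\sum_{k\in\cK}F_{k,h}(\alpha,Y)u_kw_k.
\]
If $Z>2\tau$, then $Z\leq2\sum_\cK X''_{k,h}$ by Proposition \ref{mass} (ii). So the truncation is negligible, and it remains to estimate $\int\Psi_{ij}\,d\nu$.

Condition on $(Y,\mathsf{x}_{<i},\mathsf{y}_{<j})$. Then $Y$ is constant, $\Psi_{ij}$ is a function of $(\mathsf{x}_i,\mathsf{y}_j)$, and $|\Psi_{ij}|\leq16\tau\leq\tau^2$. Proposition \ref{prod} gives
\[
\Big|\int\Psi_{ij}\,d(P\times Q)\Big|\ll2^{-h}L^{-1/20},\qquad\int|\Psi_{ij}|^2\,d(P\times Q)\ll\tau2^{-h}\#\cK.
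\]
We use the entropy inequality $\int f\,d\nu_1\leq\mathrm{KL}(\nu_1\|\nu_2)+\ln\int e^f\,d\nu_2$. Here $\nu_1$ is the conditional law of $(\mathsf{x}_i,\mathsf{y}_j)$, $\nu_2$ is the product of its marginals, and $f$ is $\pm\tau^{-2}$ times the real or imaginary part of $\Psi_{ij}$. Since $|f|\leq1$, we have $e^f\leq1+f+f^2$. After averaging over the conditioning, this yields
\[
2^h\Big|\int\Psi_{ij}\,d\nu\Big|\ll2^h\tau^2\,I(\mathsf{x}_i;\mathsf{y}_j\mid Y,\mathsf{x}_{<i},\mathsf{y}_{<j})+\frac{\#\cK}{\tau}+L^{-1/20}.
\]
The last term is negligible. By the chain rule in both indices, the mutual informations over the patch add up to the mutual information between the digits of $\alpha_1$ in $\cI$ and those of $\alpha_2$ in $\cJ$, given $Y$ and the earlier digits. This is at most $s\ln2$. By \eqref{scales}, the first two terms therefore contribute
\[
\ll2^h\tau^2s+s^2/\tau\ll2^{-t/10}s^2
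\]
per patch. Summing over the $O(L^2/s^2)$ patches and over $t\geq0$ gives $O(L^2)$. This proves Claim \ref{claim}, and hence Theorem \ref{cancel}.

\section{Proof of Theorem \ref{main}}\label{secproof}

It is enough to prove the following.

\begin{proposition}\label{final}
We have $\alpha\in\LD_2$ for $\mu$-almost every $\alpha\in\cR$.
\end{proposition}

Indeed, after an integer translation we may suppose that $U$ contains a dyadic square in $[0,1)^2$. For large $L_0$, the $\mu$-measure of this square equals its area, so $\mu(U\cap\cR)>0$ by Lemma \ref{crude}. The condition on each coordinate holds $\mu$-almost surely, since the marginals are Lebesgue. By \eqref{frostman} and the Mass Distribution Principle, the set in Theorem \ref{main} has dimension at least $2-O(c)$, with an absolute implied constant. Let $c\to0$.

\begin{proof}[Proof of Proposition \ref{final}]
Implied constants may now depend on $\alpha$. Let $N$ be large, and let $K$ be the least power of two with $2^K\geq N^2$. We show that $ND_N(\alpha)\ll K^2$.
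\medskip

\noindent$\bullet$ \emph{Almost sure bounds.} For $n_1n_2\neq0$, put $H_v:=|n_1n_2\theta_v(\alpha)|^{-1}$. Let $\cV$ be the set of primitive $v$ with $n_1>0$, $n_2\neq0$, $|n_i|\leq2^{K+1}$ and $H_v\geq1/8$. On $\cV$ we have $H_v\leq K^5$. Apart from $O(1)$ exceptions, a vector of $\cV$ with $2^{h-3}\leq H_v<2^{h-2}$ is counted by $X_{k,h}$, where $k_i:=\min(K,\lfloor\log|n_i|\rfloor)$. If $\max|n_i|\geq2^K/K$, then this cell has level $K$ and is not interior.

By Proposition \ref{mass} and the Borel--Cantelli lemma, almost every $\alpha\in\cR$ lies in $\cG_L$ and satisfies $\sum_{k,h}2^hX''_{k,h}\leq L^2$ for all large $L$. Since $2^h\tau_h\ll L$, summing over the levels $L\leq K$ gives
\begin{equation}\label{as}
\sum_{\substack{v\in\cV\\H\leq H_v<2H}}H_v\ll K^2\quad\text{for every }H,\qquad\qquad\sum_{\substack{v\in\cV\\\max|n_i|\geq2^K/K}}H_v\ll K^2.
\end{equation}

Let $A_k$ be the number of $v\in\Z^3$ with $|n_i|\leq2^{k_i}$ and $|\theta_v|\leq2^{-k_1-k_2}$. We claim that almost surely
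\begin{equation}\label{Ak}
\sum_{k_1,k_2\leq K}A_k\ll K^2.
\end{equation}
The vectors with $n=0$ contribute $O(K^2)$. A vector $v\in\cV$ has $O(H_v^{1/3})$ multiples that are counted, each for $O(\log^2(2+H_v))$ cells. By \eqref{as}, these contribute $O(\sum_\cV H_v^{1/2})=O(K^2)$. The vectors with exactly one $n_i$ equal to zero contribute a quantity of $\mu$-mean $O(K)$, because the marginals are Lebesgue. By Markov's inequality and the Borel--Cantelli lemma, this quantity is almost surely at most $K^2$ for all large $K$. This proves \eqref{Ak}.
\medskip

\noindent$\bullet$ \emph{Poisson summation.} Let $\sfs(t):=1/2-\{t\}$. Then $\one_{[0,x)}(\{t\})=x+\sfs(t)-\sfs(t-x)$. By the case $d=1$ of Beck's Theorem and Koksma's inequality, almost surely $\sup_x|\sum_{l<N}\sfs(l\alpha_i-x)|\ll K^2$ for $i=1,2$. So it suffices to bound, uniformly in $x\in\R^2$, the sum
\[
\Sigma:=\sum_{0\leq l<N}\sfs(l\alpha_1-x_1)\,\sfs(l\alpha_2-x_2).
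\]
For $j\geq0$, put $\sfs_j(t):=\sum_{n\neq0}\omega(n/2^j)e(nt)/(2\pi in)$. Poisson summation gives $|\sfs_j(t)|\ll(1+2^j\|t\|)^{-2}$. The sum $\sum_{j\leq K}\sfs_j$ is the convolution of $\sfs$ with a kernel of bounded $L^1$ norm, so it differs from $\sfs(t)$ by $O((1+2^K\|t\|)^{-2})$. The points $l\alpha_i$ with $0\leq l<N$ are $N^{-2}$-separated modulo one. Therefore
\[
\Sigma=\sum_{k_1,k_2\leq K}\ \sum_{0\leq l<N}f_k(l)+O(1),\qquad f_k(l):=\sfs_{k_1}(l\alpha_1-x_1)\,\sfs_{k_2}(l\alpha_2-x_2).
\]

Given $k$, put $M:=2^{k_1+k_2}$, and define $\chi$ on $\R$ by $\hat\chi(\theta)=\hat\one_{[0,N]}(\theta)\beta(M\theta)$. Then
\[
|\one_{[0,N)}(l)-\chi(l)|\ll(1+|l|/M)^{-2}+(1+|l-N|/M)^{-2}.
\]
By taking differences and using Lemma \ref{count} (iii), an interval of length $M$ contains $O(A_k)$ integers $l$ for which $l\alpha$ lies in a given $2^{-k_1}\times2^{-k_2}$ rectangle modulo one. So replacing $\one_{[0,N)}$ by $\chi$ costs $O(A_k)$. We now apply Poisson summation in $l$ and use $e(N\theta_v)=e(n\cdot N\alpha)$. With \eqref{Ak}, this gives
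\[
\Sigma=(2\pi i)^{-3}\big(G(N\alpha-x)-G(-x)\big)+O(K^2),
\]
where
\[
G(y):=\sum_{\substack{v\in\Z^3\\n_1n_2\neq0}}\frac{W(v)e(n\cdot y)}{n_1n_2\theta_v},\qquad
W(v):=\sum_{k_1,k_2\leq K}\omega\Big(\frac{n_1}{2^{k_1}}\Big)\omega\Big(\frac{n_2}{2^{k_2}}\Big)\beta(2^{k_1+k_2}\theta_v).
\]
\medskip

\noindent$\bullet$ \emph{Reduction to primitive vectors.} The weight $W$ is even, with values in $[0,1]$. It equals $1$ if $H_v\geq4$ and $\max|n_i|\leq2^K$. It vanishes if $H_v\leq1/8$ or $\max|n_i|\geq2^{K+1}$. Hence
\[
G(y)=\sum_{l\neq0}\frac1{l^3}\sum_{v\in\cV}\frac{W(lv)e(n\cdot ly)}{n_1n_2\theta_v}.
\]
We have $W(lv)=W(v)$ unless $H_v<4|l|^3$ or $\max|n_i|>2^K/|l|$. By \eqref{as}, replacing $W(lv)$ by $W(v)$ changes the inner sum by $O(K^2\log(2|l|))$ when $|l|\leq K$. The same bound holds when $|l|>K$, because $\sum_\cV H_v\ll K^2\log K$. The total error is thus $O(K^2)$.

Finally, $\beta(t)=\sum_{h\geq0}\omega(2^ht)$ for $t\neq0$. At a level $L\geq L_0$, the terms with $h>6\log L$ vanish because $\alpha\in\cR$. By \eqref{trunc} and \eqref{cap}, replacing $\alpha$ by $\alpha^k$ costs $O(1)$ in total. So, uniformly in $y$,
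\[
\sum_{v\in\cV}\frac{W(v)e(n\cdot y)}{n_1n_2\theta_v}=\sum_{L_0\leq L\leq K}S_L\big(\alpha,(0,y)\big)+O(1).
\]
By Theorem \ref{cancel}, the right-hand side is $O(K^2)$. Hence $G(y)\ll K^2$, and $ND_N(\alpha)\ll(\log N)^2$ as required.
\end{proof}

\end{document}
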